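\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Mn}{\mathfrak{M}_n}
\newcommand{\ED}{\operatorname{E}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\hs}{\mathrm{HS}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{propo}[Th]{Proposition}
\newtheorem{lem}[Th]{Lemma}
\newtheorem{cor}[Th]{Corollary}
\newtheorem{Def}[Th]{Definition}

\title[Rectangular random matrices without invariance]{Rectangular random matrices without invariance: concentration and strong freeness with amalgamation}
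\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the hypothesis of unitary invariance, in the theorem of asymptotic freeness with amalgamation for rectangular random matrices, can be replaced by a Poincar\'e inequality. Independent families with Poincar\'e constants $v_i^2$ are free with amalgamation over the constant matrices up to an error of order $\max_{i\ne j}v_iv_j$, and this order is optimal. If the $v_i$'s are below a fixed negative power of $\log n$, strong convergence passes from the individual families to their union, the limit being the reduced amalgamated free product. The entries may be dependent, and the ratios of the sizes of the blocks are arbitrary.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Cut the $n\times n$ matrices into blocks of sizes $q_1,\ldots,q_d$, and let $\D$ be the algebra spanned by the $d$ block projections. A rectangular matrix can then be viewed as a square matrix with a single non zero block. Extending Voiculescu's theorem \cite{V1}, Benaych-Georges proved in \cite{BG2} and in section 4 of \cite{BG1} that independent rectangular random matrices, so embedded, are asymptotically free with amalgamation over $\D$. The hypothesis is unitary invariance, and the conclusion concerns traces. Related results are in \cite{BDJ,SV}.

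Both points have since been improved for particular classes of laws. Permutation invariant families are asymptotically free over the diagonal \cite{ACDGM}. Norms of polynomials converge for GUE matrices \cite{HT} and for Haar unitary and constant matrices \cite{CM}. The closest work to ours is that of Bandeira, Boedihardjo and van Handel \cite{BBvH}. They need no invariance, and obtain strong asymptotic freeness for \emph{Gaussian} matrices whose entries have a covariance of norm $o((\log n)^{-3})$. Their theory was extended to sums of independent random matrices in \cite{BvH}; see also \cite{BKNPW}. So these results rest on a group of symmetries, or on a linear representation by independent variables.

Here we use neither. We assume that the $i$-th family satisfies a Poincar\'e inequality with constant $v_i^2$ for the Hilbert--Schmidt metric. For a GUE or a Haar unitary matrix, $v^2$ has order $1/n$. The class also contains all log-concave ensembles and is stable under Lipschitz maps. We prove the following.

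\begin{itemize}
\item Alternating products of centered matrices have expectation $O(\max_{i\neq j}v_iv_j)$ (theorem \ref{weak}). Both the threshold and the rate are sharp.
\item If $v_i(\log n)^{200}\to0$, and if each family converges strongly and in mean, then their union converges strongly to the reduced free product with amalgamation over $\D$ (theorem \ref{main}). This comes from a sharp bound on the bottom of the spectrum of a sum (theorem \ref{edge}).
\end{itemize}

To our knowledge, both statements are new for non Gaussian laws without invariance, even for $d=1$ and $v^2$ of order $1/n$. Some power of $\log n$ is necessary in the second one, but we do not find the best exponent. The Poincar\'e inequality excludes discrete laws, so our results do not contain those of \cite{ACDGM,BvH}.

Sections 1 and 2 give definitions and three lemmas. Section 3 deals with moments. Section 4 states the bound on the spectrum, which is proved in the two appendices. Section 5 applies these results to rectangular matrices.

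\section{Definitions}

On $\Mn=M_n(\C)$, we write $\|\cdot\|$, $\|\cdot\|_2$, $\|\cdot\|_1$ for the operator, Hilbert--Schmidt and trace norms, $\tr=\frac1n\Tr$, and $e_{ij}$ for the matrix units. For a random matrix $Z$, we put $|Z|_p=(\E\tr|Z|^p)^{1/p}$. A random matrix is \emph{bounded} if its norm is almost surely at most a constant. Families of matrices form a Euclidean space for $\|\cdot\|_2$, and ``Lipschitz'' always refers to this structure. Sums $\sum_e$ run over a real orthonormal basis, and $\partial_e$ is the derivative in the direction $e$.

\begin{Def}
A random element $X$ of a Euclidean space is \emph{$v$-concentrated} if $\operatorname{Var}F(X)\le v^2\,\E|\nabla F(X)|^2$ for all real $C^1$ functions $F$ with bounded gradient.
\end{Def}

The following facts are standard. Independent $v_i$-concentrated elements are jointly $(\max v_i)$-concentrated. If $\Phi$ is $K$-Lipschitz on a set carrying the law of $X$, then $\Phi(X)$ is $Kv$-concentrated (extend $\Phi$ and mollify). A $K$-Lipschitz function on $\mathbb R$ acts on Hermitian matrices as a $K$-Lipschitz map. A Haar unitary matrix of size $q$ is $Cq^{-1/2}$-concentrated \cite{MM}. A log-concave vector of $\mathbb R^N$, $N\geq2$, is $C(\|\operatorname{Cov}\|\log N)^{1/2}$-concentrated \cite{Kl}.

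Let $q_1(n),\ldots,q_d(n)$ be any positive integers with sum $n$, and identify $\D=\C^d$ with the block scalar matrices. A \emph{polynomial} is a noncommutative $*$-polynomial with coefficients in $\D$. Let $x$ be a finite family in a $C^*$-algebra with a conditional expectation $\ED$ onto $\D$. A sequence $X_n$ of families of random matrices \emph{converges in mean} to $x$, for $\|\cdot\|$ or for $|\cdot|_2$, if
$$\E P(X_n)-\ED(P(x))\longrightarrow0\qquad\text{in that norm, for every polynomial $P$.}$$
Taking normalized traces of the diagonal blocks, this implies the convergence in $\D$-distribution of \cite{BG1}. In the case of $|\cdot|_2$ one needs the ratios $q_k/n$ to be bounded below, as they are in \cite{BG1}.

\section{Preliminary lemmas}

In this section, $C$ is an absolute constant. The first lemma and its proof are those of Huang and Tropp \cite{HuT}.

\begin{lem}\label{mp}
Let $X$ be bounded and $v$-concentrated, and let $F$ be a $C^1$ map into $\Mn$ such that $\sum_e\partial_eF\,\partial_eF^*\le s^2$ and $\sum_e\partial_eF^*\partial_eF\le s^2$ at $X$, almost surely. Then $|F(X)-\E F(X)|_p\le Cpvs$ for $p\ge2$. Hence, for $p\ge\max(2,\log n)$, the variable $\|F(X)-\E F(X)\|$ has $L^p$ norm at most $Cpvs$, and exceeds $3Cpvs$ with probability at most $e^{-p}$.
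\end{lem}

\begin{proof}
By dilation, we can suppose $F$ Hermitian. Let $D=F(X)-F(X')$, with $X'$ an independent copy. For $k$ odd, $\E D^k=0$. By convexity, $\big(\frac{a^k-b^k}{a-b}\big)^2\le \frac{k^2}2(a^{2k-2}+b^{2k-2})$. So the Poincar\'e inequality, applied to the entries of $D^k$, gives
$$\E\tr D^{2k}\le v^2k^2\,\E\tr\Big(D^{2k-2}\sum_e(\partial_eD)^2\Big)\le2v^2k^2s^2|D|_{2k}^{2k-2}.$$
Thus $|D|_{2k}\le\sqrt2\,kvs$, and Jensen's inequality concludes.
\end{proof}

The next lemma is a variant of the estimate of crossings in \cite{BBvH}.

\begin{lem}\label{cross}
Let $Y,Z$ be square integrable random matrices, with $Z$ centered and $v$-concentrated, and let $\Phi(M)=\E[YMZ]$. Then
$$\sum_{i,j}\Phi(e_{ij})\Phi(e_{ij})^*\le2v^2\,\E[YY^*].$$
\end{lem}

\begin{proof}
We have $\E|\Tr(MZ)|^2\le2v^2\|M\|_2^2$. By duality, $\|\E[\xi Z]\|_2^2\le2v^2\E|\xi|^2$ for every scalar variable $\xi$. For a vector $u$, take $\xi=(u^*Y)_i$ and sum over $i$.
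\end{proof}

Taking adjoints, we get $\sum\Phi(e_{ij})^*\Phi(e_{ij})\le2v^2\E[Z^*Z]$ when it is $Y$ which is centered and $v$-concentrated. The last lemma gains a factor $\la$ when $Y$ is a product of two delocalized matrices.

\begin{lem}\label{level}
Let $p\ge\max(2,\log n)$ and $\la\ge e^{-p}$. Let $Z$ be bounded, centered and $v$-concentrated. Let $\psi,\chi$ be random matrices, possibly dependent on $Z$, such that
$$\E[\psi\psi^*]\le\la,\quad\E[\chi^*\chi]\le\la,\quad\E\|\psi\|_2^2\le1,\quad\E\|\chi\|_2^2\le1,\quad\|\psi\|_2\le e^p.$$
Then $\sum_{i,j}\|\E[(\psi\chi)^*e_{ij}Z]\|_2^2\le Cp^2v^2\la$.
\end{lem}

\begin{proof}
By duality, the sum is the supremum of $|\E\Tr((\psi\chi)^*T)|^2$ over the matrices $T=\sum_{j,k}Z_{jk}\tau_{jk}$, where the $\tau_{jk}\in\Mn$ are constant and $\sum\|\tau_{jk}\|_2^2=1$. Put
$$A=\la+\sum\tau_{jk}\tau_{jk}^*,\qquad B=\la+\sum\tau_{jk}^*\tau_{jk},\qquad T'=A^{-1/2}TB^{-1/2}.$$
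Then $|\Tr((\psi\chi)^*T)|\le\|T'\|\,ab$, where $a=\|A^{1/2}\psi\|_2$ and $b=\|\chi B^{1/2}\|_2$ satisfy $\E a^2\le2\la$ and $\E b^2\le2\la$. Lemma \ref{mp} applies to $T'$, as a function of $Z$, with $s^2=2/\la$. So $\|T'\|\le Cpv\la^{-1/2}$ outside an event of probability $e^{-6p}$, and the $L^4$ norm of $\|T'\|$ obeys the same bound. As $a^2\le2\la e^{3p}$, we get $\E[\|T'\|^2a^2]\le Cp^2v^2$. The Cauchy--Schwarz inequality concludes.
\end{proof}

\section{Concentration and freeness over the constant matrices}

\begin{Th}\label{weak}
Let $Z_1,\ldots,Z_m$ be centered random matrices with $\|Z_j\|\le1$, carrying labels $i(1),\ldots,i(m)$ with $i(j)\ne i(j+1)$. Suppose that the families $(Z_j:i(j)=i)$ are independent, and that the $i$-th one is $v_i$-concentrated. Put $\delta=\max_{i\ne i'}v_iv_{i'}$. Then, for $p\ge2$ and $n\geq2$,
$$|\E[Z_1\cdots Z_m]|_p\le C_m\,p\,\delta,\qquad\|\E[Z_1\cdots Z_m]\|\le C_m\,\delta\log n,$$
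where $C_m$ depends only on $m$.
\end{Th}

The $Z_j$'s can be centered polynomials, with arbitrary bounded constant coefficients, in independent concentrated families. So the theorem says that these families are almost free with amalgamation over $\Mn$, the conditional expectation being $\E$.

\begin{proof}
The second bound follows from the first one with $p$ of order $\log n$.

\emph{Step I.} Let $X=(X_j)$ and $Y=(Y_j)$ be two independent families of centered contractions, which are $v_X$- and $v_Y$-concentrated. Let $\E_Y$ denote integration over $Y$, and put $\mathring Z=Z-\E_YZ$. Define
$$L_1=Y_1,\quad L_{j+1}=\mathring L_jX_jY_{j+1},\quad b_j=\E_YL_j,\qquad R_{m-1}=Y_m,\quad R_{j-1}=Y_jX_j\mathring R_j.$$
We have $\E_Y[\mathring L_jX_j\mathring R_j]=\E_Y[L_jX_j\mathring R_j]=\E_Y[\mathring L_{j-1}X_{j-1}\mathring R_{j-1}]$. Hence
$$b_m=\E_Y[\mathring L_jX_j\mathring R_j]\qquad\text{for every }j<m.$$
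Neither $L_j$ nor $R_j$ depends on $X_j$, so the derivative of $b_m$ with respect to $X_j$ is $M\mapsto\E_Y[\mathring L_jM\mathring R_j]$. For fixed $X$, the matrices $\mathring L_j,\mathring R_j$ are centered, bounded by $C_m$, and $C_m$-Lipschitz in $Y$. By lemma \ref{cross}, lemma \ref{mp} applies to $b_m$ with $s=C_mv_Y$. Therefore
\begin{equation}\label{bm}|b_m-\E b_m|_p\le C_m\,p\,v_Xv_Y.\end{equation}

\emph{Step II.} Let $W=Y_1X_1\cdots X_{m-1}Y_m$. We prove that $|\E_YW|_p\le C_mp\,v_Xv_Y$ by induction on $m$, together with the statement in which $X$ and $Y$ are exchanged. The case $m=1$ is trivial. By definition of the $L_j$'s,
$$\E_YW=b_m+\sum_{j<m}b_jX_j\,\E_Y[Y_{j+1}X_{j+1}\cdots Y_m].$$
The induction hypothesis and \eqref{bm} thus bound $|\E_YW-\E W|_p$. The exchanged hypothesis bounds $\E W=\E\big[Y_1\,\E_X[X_1Y_2\cdots X_{m-1}]\,Y_m\big]$. This closes the induction. The theorem follows for two labels, since an initial or final letter $X_j$ factors out of $\E_Y$.

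\emph{Step III.} We now use induction on the number of labels. Fix a label $i$, and consider the maximal subwords $V$ which avoid it. By induction, $|\E V|_p\le C_mp\delta$, so each $V$ can be replaced by $V-\E V$. These matrices are bounded, centered, independent of the $i$-th family, and jointly $(C_m\max_{i'\ne i}v_{i'})$-concentrated. The case of two labels applies.
\end{proof}

\subsubsection*{Remarks about the previous theorem}
(1) The condition $\delta\to0$ cannot be weakened to $\delta=O(1)$, whatever the ratio $v_1/v_2$. Take independent Haar unitaries $U,V$ of sizes $n_1,n_2$. Then $U\otimes I$ and $I\otimes V$ are centered and commute, and one can take $v_1^2=Cn_2/n_1$ and $v_2^2=Cn_1/n_2$.

(2) The rate is optimal. Let $U,V$ be block diagonal, with $n/q$ independent Haar unitary blocks of size $q$ each. Then $\delta\le C/q$, and $\E[UV\bar U\bar V]=I/q$.

\section{The bottom of the spectrum of a sum}

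\begin{Th}\label{edge}
For every $\eps\in(0,1)$ there is $n_0$ such that the following holds for $n\ge n_0$. Let $S_1,S_2$ be independent, bounded, positive definite random $n\times n$ matrices, which are $(\log n)^{-200}$-concentrated and satisfy
$$\E[S_1^{-1}]\le I,\qquad\E[S_2^{-1}]\le I.$$
Then $S_1+S_2\ge(1-\eps)I$ with probability at least $1-e^{-\eps(\log n)^4/4}$.
\end{Th}

Note that $n_0$ does not depend on the bound on the $S_i$'s. The inequality plays the role of Lehner's formula \cite{Le}. The constant $1$ is the one given by free probability, since the theorem implies the exact norms of section 5.

The proof is postponed to the appendices. Approximate subordination (appendix A) shows that an eigenvector below $1-\eps$ must be delocalized. This does not exclude it, because it weighs $1/n$ in the trace. In appendix B, we move $S_1$ and $S_2$ upwards by a proximal map, in the sense of convex analysis. This map improves the Poincar\'e inequality in the directions where the eigenvectors are heavy, which makes lemma \ref{level} applicable. We deduce that the move hardly raises the bottom of the spectrum as long as it lies below $1$. As a large move does raise it above $1$, it cannot have been far below $1$ at the start.

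\section{Asymptotic freeness with amalgamation over $\D$ of rectangular random matrices}

For $i=1,\ldots,r$, let $\A_i$ be a unital $C^*$-algebra generated by $\D$ and a finite family $x^{(i)}$. Suppose that it has a conditional expectation onto $\D$ with faithful GNS representation. Let $(\A,\ED)$ be the reduced free product of the $\A_i$'s with amalgamation over $\D$ \cite[\S4.7]{BO}, and let $x$ be the union of the $x^{(i)}$'s.

\begin{Th}\label{main}
Let $X_n^{(1)},\ldots,X_n^{(r)}$ be independent families of random $n\times n$ matrices, bounded uniformly in $n$, with union $X_n$. Suppose that $X_n^{(i)}$ is $v_i(n)$-concentrated, and put $\delta=\max_{i\ne j}v_iv_j$.
\begin{itemize}
\item[(a)] If $\delta\to0$ and each $X_n^{(i)}$ converges in mean to $x^{(i)}$ for $|\cdot|_2$, then $X_n$ converges in mean to $x$ for $|\cdot|_2$. The same holds for $\|\cdot\|$ if $\delta\log n\to0$.
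\item[(b)] Suppose that, for each $i$, $v_i(\log n)^{200}\to0$, that $X_n^{(i)}$ converges in mean to $x^{(i)}$ for $\|\cdot\|$, and that for every polynomial $P$,
\begin{equation}\label{noout}\|P(X_n^{(i)})\|\le\|P(x^{(i)})\|+o(1)\quad\text{in probability.}\end{equation}
Then $\|P(X_n)\|\to\|P(x)\|$ in probability, for every polynomial $P$.
\end{itemize}
\end{Th}

\begin{proof}
Every polynomial is the sum of an element of $\D$ and of alternating products $P_1\cdots P_m$, where $P_j$ involves one family and $\ED(P_j(x))=0$. We have $\E P_j(X_n)\to0$, so each $P_j(X_n)$ can be replaced by its centered version. Then (a) follows from theorem \ref{weak}.

For (b), by (a) and induction, we can suppose that $r=2$.

\emph{Step I.} Let $\mathcal M$ be the $C^*$-algebra of uniformly bounded sequences of random matrices, modulo those whose norm tends to $0$ in probability. The expectation $\E$ acts on $\mathcal M$. By hypothesis, $x^{(i)}\mapsto(X_n^{(i)})_n$ defines $*$-homomorphisms $\pi_i:\A_i\to\mathcal M$ which agree on $\D$, and $\E\circ\pi_i=\pi_i\circ\ED$. We claim that, for all $k$ and all self-adjoint $a_i\in M_k(\A_i)$,
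\begin{equation}\label{cp}a_1+a_2\ge0\quad\Longrightarrow\quad\pi_1(a_1)+\pi_2(a_2)\ge0.\end{equation}

Granting this, we use Pisier's linearization argument \cite{Pi}. The map $a_1+a_2\mapsto\pi_1(a_1)+\pi_2(a_2)$ is well defined, unital and completely positive on $\A_1+\A_2$. Represent $\mathcal M$ faithfully on a Hilbert space. By Arveson's theorem, the map has a completely positive extension $\pi$ to $\A$. Its multiplicative domain contains $\A_1$ and $\A_2$, so $\pi$ is a $*$-homomorphism into $\mathcal M$.

By (a), $\E\circ\pi=\pi\circ\ED$. So $\ker\pi$ is an ideal on which $\ED$ vanishes, and $\pi$ is isometric. Since the variance of $\|P(X_n)\|$ tends to $0$, this means that $\limsup\E\|P(X_n)\|=\|P(x)\|$. The same holds along every subsequence, and (b) follows.

\emph{Step II.} To prove \eqref{cp}, we can suppose that $a=a_1+a_2$ is invertible. We recall the subordination property \cite{V2}: there are self-adjoint $\omega_i\in M_k(\D)$ such that $a_i+\omega_i$ is positive and invertible, and
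$$\ED(c\,a^{-1})=\ED\big(c\,(a_i+\omega_i)^{-1}\big)\qquad\text{for }c\in M_k(\A_i).$$
Indeed, the free product module over $M_k(\D)$ is $F_1\oplus(F\otimes F_1)$, where $F_1$ is the GNS module of $M_k(\A_1)$ and $F$ is spanned by the words ending in the second algebra. The compression of $a$ to $F\otimes F_1$ acts on $F$ only, and $a\xi=(a_1+\ED a_2)\xi+(a_2-\ED a_2)\otimes\xi$ for $\xi\in F_1$. So the Schur complement of $a$ on $F_1$ has the form $a_1+\omega_1$. The case $i=2$ is symmetric.

Let $g=\ED(a^{-1})$. Taking $c=a_i$ and adding gives $\omega_1+\omega_2=g^{-1}$. So the positive invertible elements $s_i=g^{1/2}(a_i+\omega_i)g^{1/2}$ satisfy
$$\ED(s_i^{-1})=1,\qquad s_1+s_2-1=g^{1/2}ag^{1/2}.$$

\emph{Step III.} Fix $\eps\in(0,1)$. Choose self-adjoint matrices of polynomials $P_i$ such that $s_i+\eps\le P_i(x^{(i)})\le s_i+2\eps$. Then $\|\ED(P_i(x^{(i)})^{-1})\|<1$. Let $S_i$ be obtained from $P_i(X_n^{(i)})$ by clipping its eigenvalues to a compact interval of $(0,\infty)$ which contains the spectrum of $P_i(x^{(i)})$.

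The sequence $S_i$ represents $\pi_i(P_i(x^{(i)}))$, so $\E[S_i^{-1}]\le I$ for $n$ large. It is $O(v_i)$-concentrated. Theorem \ref{edge}, in dimension $kn$, gives $\pi_1(s_1)+\pi_2(s_2)\ge1-5\eps$. Letting $\eps\to0$, we get \eqref{cp}.
\end{proof}

\subsubsection*{Remarks about the previous theorem}
(1) Convergence in mean is the right substitute for invariance. If $X_n'$ is an independent copy of $X_n$ and $\ED(P(x))=0$, then $\E\tr(P(X_n)P(X_n')^*)=|\E P(X_n)|_2^2$. So, when the $q_k/n$ are bounded below and $v\to0$, independent copies of a bounded family which converges in $\D$-distribution are asymptotically free over $\D$ \emph{if and only if} it converges in mean for $|\cdot|_2$.

Convergence in mean follows from convergence in $\D$-distribution if the law is invariant under conjugation by a group of unitaries whose commutant is $\D$. The signed permutations of the blocks form such a group, and so do the products of their clock and shift matrices.

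(2) The projection onto a ball of the operator norm is $1$-Lipschitz and commutes with unitary conjugations. So families whose norms are below a constant with probability tending to one can be truncated, and the hypotheses checked on the truncation. For log-concave families with $\|\operatorname{Cov}\|\le(\log n)^{-402}$, the concentration hypotheses of (a) and (b) then hold, whatever the dependence between the entries.

(3) Part (b) fails if one only assumes $v_i\to0$. Take $\D=\C$ and the matrices $U,V$ of remark (2) of section 3, with $q\to\infty$ and $q^2=o(\log n)$. All the other hypotheses hold. But with high probability some pair of corresponding blocks is close to $(I,I)$. So $\|U+U^*+V+V^*\|\to4$, whereas the free value is $2\sqrt3$.

\subsubsection*{Comparison with section 4 of \cite{BG1}}
The Gaussian blocks (after truncation), the Haar unitary blocks and the bounded constant matrices considered there fall under the following corollary.

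\begin{cor}
Let $X_n^{(1)},\ldots,X_n^{(r)}$ be independent and uniformly bounded. Suppose that each $X_n^{(i)}$ converges in $\D$-distribution, in probability, to $x^{(i)}$, and that all of them but one have a law invariant under conjugation by the block diagonal unitaries. Put $q=\min_kq_k$. If $q/\log n\to\infty$, the families are asymptotically free with amalgamation over $\D$. If $q/(\log n)^{400}\to\infty$ and \eqref{noout} holds, then $\|P(X_n)\|\to\|P(x)\|$ in probability for every polynomial $P$.
\end{cor}

\begin{proof}
Conjugate each family by an independent Haar block diagonal unitary $U_i$. This does not change the law of the block traces and norms of polynomials. Pass to a subsequence along which the convergences in the hypotheses are almost sure, and condition on the original families. The new families are $Cq^{-1/2}$-concentrated. They converge in mean, because $\E[U_iMU_i^*]$ is the element of $\D$ given by the normalized block traces of $M$. Theorem \ref{main} applies.
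\end{proof}

\subsubsection*{Question}
What is the best exponent in theorem \ref{edge}? It is at most $200$, and by remark (3) it is at least $1/4$.

\appendix

\section{Approximate subordination}

Fix $R\ge1$ and $\gamma\in(0,1)$; here $C$ depends only on them. Let $A_1,A_2$ be independent and $v$-concentrated, with $0<A_i\le R$ and $\E[A_i^{-1}]\le I$. Let $\E_i$ denote integration over $A_i$. Put
$$G(z)=(A_1+A_2-z)^{-1},\qquad g_1=\E_2G,\qquad g_2=\E_1G,$$
and $\Lambda=\{-3<\re z<1-\gamma,\ |\im z|<1\}$. For unitarily invariant matrices, estimates like (iii) below are due to Kargin \cite{Ka}. The fixed point formulation is that of \cite{BMS}, and the cancellation in \eqref{dtheta} is an approximate form of the coalgebra property of \cite{V2}.

\begin{propo}\label{sub}
There are holomorphic maps $\omega_1,\omega_2:\Lambda\to\Mn$, Hermitian on the real axis, with $\re\omega_i\ge\gamma$ and $\|\omega_i\|\le C$, such that the matrices $r_i=(A_i+\omega_i)^{-1}$ have the following properties.
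\begin{itemize}
\item[(i)] $g:=\E r_1=\E r_2=(\omega_1+\omega_2+z)^{-1}$.
\item[(ii)] Put $\K_iM=g^{-1}\E[r_iMr_i]g^{-1}-M$ and $\K(M_1,M_2)=(\K_2M_2,\K_1M_1)$. Then $1-\K$ has an inverse, bounded by $C$ for the operator norm.
\item[(iii)] If $\eta=|\im z|>0$ and $p\ge\max(2,\log n)$, then $\|g_i(z)-r_i(z)\|\le Cpv^2\eta^{-7}$ with probability at least $1-e^{-p}$.
\end{itemize}
\end{propo}

\begin{proof}
\emph{Step I.} For $\theta\in\Mn$ with $\re\theta\ge c>0$, put $\gamma_i(\theta)=\E(A_i+\theta)^{-1}$ and $h_i(\theta)=\gamma_i(\theta)^{-1}-\theta$. We claim that
\begin{equation}\label{hi}\re h_i(\theta)\ge1,\qquad\|h_i(\theta)\|\le R+R^2/c.\end{equation}
For a unit vector $u$, let $\xi=(A_i+\theta)^{-1}\gamma_i(\theta)^{-1}u$. Then $\E\xi=u$, and $(A_i+\theta)\xi$ is constant. With $\xi_0=\xi-u$, it follows that
$$u^*h_iu=\E[\xi^*A_i\xi]+\E[\xi_0^*\theta\xi_0],\qquad \E[\xi_0^*(A_i+\theta)\xi_0]=-\E[\xi_0^*A_iu],\qquad h_iu=\E[A_i\xi].$$
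As $\xi^*A_i\xi\ge2\re u^*\xi-u^*A_i^{-1}u$, the first identity gives $\re h_i\ge1$. The second gives $\|\xi_0\|_{L^2}\le R/c$, and the third then bounds $\|h_i\|$.

Let $K=R+2R^2/\gamma+5$, and let $\mathcal U$ be the set of pairs with $\re\theta_i>\gamma/2$ and $\|\theta_i\|<K$. For $z\in\Lambda$, the map
$$\Psi_z(\theta_1,\theta_2)=(h_2(\theta_2)-z,\ h_1(\theta_1)-z)$$
sends $\mathcal U$ into $\mathcal U_0=\{\re\theta_i\ge\gamma,\ \|\theta_i\|\le K-1\}$. So, for any pair $w$ of norm less than $\gamma/4$, $\Psi_z+w$ maps $\mathcal U$ strictly inside itself. By the Earle--Hamilton theorem \cite{EH}, it has a unique fixed point $\omega(z,w)$, which is the limit of its iterates. This point is thus holomorphic in $(z,w)$, and it is bounded by $K$.

Put $(\omega_1,\omega_2)=\omega(z,0)$. It is Hermitian for real $z$, by uniqueness, and it satisfies (i). The differential of $\Psi_z$ at this point is $\K$. So $(1-\K)^{-1}=\partial_w\omega(z,0)$, and Cauchy's estimates give (ii), as well as $\|\omega(z,w)-\omega(z,0)\|\le C\|w\|$.

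\emph{Step II.} We have $\|g_i\|\le1/\eta$, and $\|g_i^{-1}\|\le C/\eta$ by considering $\im g_i$. Put $\Theta_i=g_i^{-1}-A_i$, which is a function of $A_i$. Then
\begin{equation}\label{dtheta}\partial_e\Theta_1=g_1^{-1}\E_2[GeG]g_1^{-1}-e=\E_2\big[g_1^{-1}(G-g_1)\,e\,(G-g_1)g_1^{-1}\big].\end{equation}
The factors on both sides of $e$ are centered, bounded by $C\eta^{-2}$, and $C\eta^{-3}$-Lipschitz in $A_2$. The same holds for $\Theta_2$. Let $\theta_i=\E\Theta_i$. By lemmas \ref{cross} and \ref{mp}, $\|\Theta_i-\theta_i\|$ is at most $Cpv^2\eta^{-5}$, in expectation and with probability at least $1-e^{-p}$.

\emph{Step III.} Put $\eps_0=pv^2\eta^{-6}$. We can suppose $\eps_0$ smaller than a constant depending on $R,\gamma$, as (iii) is trivial otherwise. From $(A_1+A_2-z)G=1$ and $A_ig_i=1-\Theta_ig_i$, we get $\E[\Theta_1g_1]+\E[\Theta_2g_2]+z\E G=1$. Hence
$$(\theta_1+\theta_2+z)\,\E G=1+O(\eps_0).$$
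If $\theta=(\theta_1,\theta_2)\in\mathcal U$, the resolvent identity also gives $\E G=\gamma_i(\theta_i)+O(\eps_0)$. Since $\gamma_i(\theta_i)^{-1}$ is bounded by \eqref{hi}, we obtain $\theta=\Psi_z(\theta)+w$ with $\|w\|\le C\eps_0<\gamma/4$. In particular, $\theta$ then lies in a fixed compact subset of $\mathcal U$.

If $\re z=-2$, then $\Theta_1=h_2(A_1-z)-z$ with $A_1$ frozen, and similarly for $\Theta_2$. So $\theta\in\mathcal U_0$ by \eqref{hi}. By continuity along horizontal lines, $\theta\in\mathcal U$ for all $z\in\Lambda$ with $|\im z|=\eta$. Thus $\theta=\omega(z,w)$ and $\|\theta_i-\omega_i\|\le C\eps_0$. Finally, $g_i-r_i=g_i(\omega_i-\Theta_i)r_i$ gives (iii).
\end{proof}

\section{Proof of theorem \ref{edge}}

Put
$$\alpha=\eps/4,\quad R=1+1/\alpha,\quad L=\log n,\quad v=L^{-200},\quad\beta=L^4,\quad\kappa=L^{-2}.$$
Constants $C$ depend only on $\alpha$, and $n$ is large in terms of $\alpha$.

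\subsection*{Step I: moving the matrices upwards}
For $s>-1/\alpha$, let $\phi(s)=(1+\alpha)s/(1+\alpha s)$. This function is operator monotone and operator concave. For $s>0$,
$$0<\phi(s)\le R,\qquad\phi(s)\le(1+\alpha)s,\qquad\phi(s)^{-1}=(s^{-1}+\alpha)/(1+\alpha).$$
Its differential at a matrix $s$ is $e\mapsto(1+\alpha)JeJ$, where $J=(1+\alpha s)^{-1}$.

For a bounded random Hermitian matrix $H$, put $\mathcal F(H)=-\beta^{-1}\log\E\Tr e^{-\beta H}$. This functional is concave and increasing, and $\Pb(\la_{\min}(H)\le\mathcal F(H)-\alpha)\le e^{-\alpha\beta}$. As $(1-3\alpha)/(1+\alpha)\ge1-\eps$, it suffices to prove that
\begin{equation}\label{goal}\mathcal V_\infty:=\mathcal F(\phi(S_1)+\phi(S_2))\ge1-2\alpha.\end{equation}

For $\la>0$, let $\mathcal V(\la)$ be the maximum of
$$\mathcal F(\phi(S_1')+\phi(S_2'))-\frac\la2\sum_i\E\|S_i'-S_i\|_2^2$$
over all square integrable $S_i'\ge0$ such that $S_i'$ is a function of $S_i$. This is a continuous and strongly concave problem. It has a unique maximizer, which depends continuously on $\la$. For this maximizer, put
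$$A_i=\phi(S_i'),\quad H=A_1+A_2,\quad t=\mathcal F(H),\quad\Pi=e^{-\beta(H-t)},\quad\rho_i=\E[\Pi\,|\,S_i],$$
$$D_i=S_i'-S_i,\qquad J_i=(1+\alpha S_i')^{-1},\qquad\mathcal E=\la\sum_i\E\|D_i\|_2^2.$$
Then $\E\Tr\Pi=1$, $-L/\beta\le t\le2R$, $t=\mathcal V+\mathcal E/2$ and $\mathcal V'=-\mathcal E/(2\la)$.

Testing the first order condition against the admissible competitor $S_i+\la^{-1}(1+\alpha)J_i\rho_iJ_i$ gives
\begin{equation}\label{kkt}\la D_i=(1+\alpha)J_i\rho_iJ_i.\end{equation}
Thus $S_i'\ge S_i$, and so $\E[A_i^{-1}]\le I$. Also $0\le J_iD_iJ_i\le J_iS_i'J_i\le1/(4\alpha)$, whence
\begin{equation}\label{en}\mathcal E=(1+\alpha)\sum_i\E\Tr(\rho_iJ_iD_iJ_i)\le1/\alpha.\end{equation}
In particular, $\mathcal V(\la)\to\mathcal V_\infty$ as $\la\to\infty$.

\subsection*{Step II: an improved Lipschitz bound}
Keep $t$ and the law of $A_2$ fixed. The function $u(A)=-\beta^{-1}\E\Tr e^{-\beta(A+A_2-t)}$ is smooth, negative, concave and increasing, with $\nabla u(A_1)=\rho_1$. The concave function $u\circ\phi$ tends to $-\infty$ at the boundary of $\{s>-1/\alpha\}$. So, for every Hermitian $S$, the equation
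$$s-\la^{-1}\nabla(u\circ\phi)(s)=S$$
has a unique solution $s$, which is smooth in $S$ and satisfies $s\ge S$. By \eqref{kkt}, $s=S_1'$ when $S=S_1$.

Let $S\ge0$, and let $e'$ and $\hat e$ be the derivatives of $s$ and $\phi(s)$ in the direction $e$. We have
$$D^2\phi[e',e']=-\tfrac{2\alpha}{1+\alpha}\,\hat e\,(1+\alpha s)\,\hat e\le-\alpha\hat e^2.$$
Differentiate the equation and pair it with $e'$. Writing $\rho_1=\nabla u(\phi(s))$ and using the concavity of $u$, we get
$$\|e'\|_2^2+\frac\alpha\la\Tr(\rho_1\hat e^2)\le\Tr(e'e).$$
Therefore
\begin{equation}\label{lip}\|\hat e\|_2\le2\|e\|_2,\qquad\|(1+\rho_1/\la)^{1/2}\hat e\|_2\le C\|e\|_2.\end{equation}
The same holds for the index $2$. In particular, $A_1$ and $A_2$ are $2v$-concentrated.

The function $\log\Tr\Pi$ is $\beta$-Lipschitz in $H$, and its mean is at most $0$. By lemma \ref{mp} with $p=L^5$,
\begin{equation}\label{trpi}\Pb(\Tr\Pi>3)\le e^{-L^5}.\end{equation}
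As $\Tr\Pi\le e^{CL^4}$ surely, $\E(\Tr\Pi)^2\le C$. By \eqref{kkt}, $\mathcal E\le C/\la$.

\subsection*{Step III: reduction to an estimate of $\mathcal E$}
We shall prove that
\begin{equation}\label{key}n^{-2}\le\la\le n\ \text{ and }\ t\le1-\alpha\quad\Longrightarrow\quad\mathcal E\le C\kappa.\end{equation}
Let us first deduce \eqref{goal}. Suppose that $\mathcal V_\infty<1-2\alpha$. Since $\mathcal E\le C/\la$, both $\mathcal V(n)$ and $t(n)$ are at most $1-2\alpha+C/n$. The competitor $S_i'=S_i+I$ shows that $t(n^{-2})\ge2-L/\beta-1/n>1$. Let $\la_0$ be the largest $\la\le n$ such that $t(\la)=1-\alpha$. Then $\la_0\geq n^{-2}$, and \eqref{key} applies on $[\la_0,n]$. So
$$1-\alpha=\mathcal V(n)+\int_{\la_0}^n\frac{\mathcal E(\la)}{2\la}\,d\la+\frac{\mathcal E(\la_0)}2\le1-2\alpha+\frac Cn+C\kappa L.$$
This is absurd, since $\kappa L\to0$.

From now on, $\la$ is as in \eqref{key}. All the quantities below are surely at most $e^{CL^4}$, so events of probability $e^{-L^5/3}$ contribute negligibly to expectations. Here \emph{negligible} means $O(n^{-10})$.

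\subsection*{Step IV: good values of $S_1$}
Fix $S_1$, and let $\Hh$ be the Hilbert space of square integrable $\C^n$-valued functions of $S_2$. Random matrices act on it by multiplication. A random matrix $\chi$ can also be seen as an operator $\C^n\to\Hh$. We write $\dagger$ for adjoints of such operators, so that $\chi^\dagger\chi'=\E_2[\chi^*\chi']$, and $\|\cdot\|_{\mathrm{op}}$, $\|\cdot\|_\hs$ for their norms.

Let $\iota:\C^n\to\Hh$ be the inclusion of the constants. Put
$$Q=1-\iota\iota^\dagger,\qquad\Hh_0=Q\Hh,\qquad\tilde H=QH|_{\Hh_0},\qquad V=QH\iota=A_2-\E A_2.$$
The spectra of $H$ and $\tilde H$ lie in $[0,2R]$. With $h(x)=e^{-\beta(x-t)/2}$, put
$$W=h(H)\iota,\qquad\tilde W=h(\tilde H)V,\qquad\Sigma_1=\tilde W^\dagger\tilde W,\qquad P=1_{(-\infty,t+\alpha/2]}(H).$$
Note that $W^\dagger W=\rho_1$, and that $\|(1-P)W\|_\hs$ is negligible.

Apply proposition \ref{sub} with $\gamma=\alpha/4$, and write $r_i,\omega_i,g,\K$ for the values at $z=t$. We claim that, outside a set of values of $S_1$ of probability at most $e^{-L^5/3}$,
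\begin{gather}
\|W\|_\hs\le2,\qquad\|(H-t)W\|_\hs\le C\kappa,\label{g1}\\
\|P\iota\|_{\mathrm{op}}\le CL^{-20},\qquad\|\iota^\dagger(1-P)(H-t)^{-1}\iota-r_1\|\le CL^{-20}.\label{g2}
\end{gather}
We call the remaining values \emph{good}.

Indeed, by \eqref{trpi}, we can suppose that $\Tr\Pi\le3$ with conditional probability at least $1-e^{-L^5/2}$. On this event $H\ge t-2/\beta$, and the eigenvalues of $H$ above $t+\kappa$ have weight at most $e^{-L^2}$ in $\Pi$. This gives \eqref{g1}, and also
\begin{equation}\label{hpi}\E\|(H-t)\Pi\|_1\le C\kappa.\end{equation}

Next take $\eta=L^{-40}$. By proposition \ref{sub}(iii) with $p=L^5$, we can suppose that $\|g_1(z)-r_1(z)\|\le\eta$ at $z=t+iL^{-20}$, and at the points $z=x+i\eta$, where $x$ runs over an $\eta$-net of $[0,t+\alpha/2]$ of size $O(1/\eta)$. As $r_1(z)$ is bounded, holomorphic and Hermitian on the real axis,
$$\E_2\,1_{[x-\eta,x+\eta]}(H)\le2\eta\im g_1(x+i\eta)\le C\eta^2.$$
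Summing over $x$ gives $\iota^\dagger P\iota\le CL^{-40}$. The second bound in \eqref{g2} then follows by comparing both terms with $g_1(t+iL^{-20})$.

\subsection*{Step V: relation between $\rho_1$ and $\Sigma_1$}
We prove that, for $S_1$ good,
\begin{equation}\label{rs}\Tr\Sigma_1\le C,\qquad\|\rho_1-r_1\Sigma_1r_1\|_1\le C\kappa.\end{equation}

For $c\ge1$, we have $\tanh(cx)/x=\int m_c(s)e^{isx}ds$, where $m_c\ge0$ is even, $\int m_c=c$ and $\int s^2m_c(s)\,ds\le c^3$. This follows from the partial fraction expansion of $\tanh$. For an operator $X:\Hh\to\Hh_0$, put
$$\mathsf K(X)=\int m_{\beta/4}(s)\,e^{is\tilde H}Xe^{-isH}\,ds.$$
The map $\mathsf K$ has norm at most $\beta$, for $\|\cdot\|_{\mathrm{op}}$ and for $\|\cdot\|_\hs$. On Hilbert--Schmidt operators, let $x$ denote left multiplication by $\tilde H$ and $y$ right multiplication by $H$. These are commuting self-adjoint operators, and $\mathsf K=k(x-y)$ with $k(x)=\tanh(\beta x/4)/x$.

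We have
$$\frac{h(x)-h(y)}{x-y}=-(h(x)+h(y))\,k(x-y),\qquad QH-\tilde HQ=V\iota^\dagger.$$
So the divided difference formula gives
\begin{equation}\label{doi}h(\tilde H)Q-Qh(H)=\mathsf K(\tilde W\iota^\dagger)+\mathsf K(V\iota^\dagger)h(H).\end{equation}

Apply this to $\iota$. In the rest of this step, errors are measured in $\|\cdot\|_\hs$. By \eqref{g1} and \eqref{g2}, the terms $\iota^\dagger W$ and $\mathsf K(V\iota^\dagger)W=\mathsf K(VW^\dagger)\iota$ are $O(L^{-16})$, and $\mathsf K(\tilde W\iota^\dagger)P\iota$ is $O(L^{-16}\|\tilde W\|_\hs)$.

Up to a negligible error, $\tilde W$ equals $\tilde W_0=\tilde P\tilde W$, where $\tilde P=1_{(-\infty,t+\alpha/4]}(\tilde H)$. For $x\le t+\alpha/4$ and $y>t+\alpha/2$, $k(x-y)$ equals $(y-x)^{-1}$ up to a negligible error. For $X:\C^n\to\tilde P\Hh_0$, define
$$\mathcal G(X)=\big[(y-x)^{-1}\big(X\iota^\dagger(1-P)\big)\big]\iota.$$
We have obtained
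\begin{equation}\label{qw}QW=-\mathcal G(\tilde W_0)+O\big(L^{-16}(1+\|\tilde W\|_\hs)\big).\end{equation}

The map $\mathcal G$ is bounded and commutes with left multiplication by $\tilde H$. By \eqref{g2},
$$\langle X,\mathcal G(X)\rangle\ge\frac1{2R}\|X\iota^\dagger(1-P)\|_\hs^2\ge\frac1{4R}\|X\|_\hs^2.$$
So \eqref{qw} first gives $\|\tilde W\|_\hs\le C$. Next, $(\tilde H-t)QW=Q(H-t)W-V\iota^\dagger W$ is $O(\kappa)$ by \eqref{g1}, so \eqref{qw} gives $(\tilde H-t)\tilde W_0=O(\kappa)$. Since
$$\frac1{y-x}-\frac1{y-t}=\frac{x-t}{(y-x)(y-t)},$$
we deduce from \eqref{g2} that $\mathcal G(\tilde W_0)=\tilde Wr_1+O(\kappa)$. Thus $W=-\tilde Wr_1+O(\kappa)$, and \eqref{rs} follows.

\subsection*{Step VI: concentration of $\Sigma_1$}
Put $U=(\la+\Sigma_1)^{1/2}$, which is a smooth function of $S_1$. We prove that
\begin{equation}\label{cu}\E\|U-\E U\|_2^2\le\kappa^2.\end{equation}

When $S_1$ moves in the direction $e$, $V$ is unchanged and $\tilde H$ moves in the direction $\hat e$. The divided difference formula for $h^2$ gives $\partial_e\Sigma_1=-M(e)-M(e)^*$, where
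$$M(e)=\int m_{\beta/2}(s)\,\big(h(\tilde H)^2Z_s\big)^\dagger\,\hat e\,Z_s\,ds,\qquad Z_s=e^{-is\tilde H}V.$$
The random matrix $Z_s$ is centered. By Duhamel's formula,
$$Z_s=e^{-isH}V+i\int_0^se^{-i(s-s')H}\,\iota\,V^\dagger Z_{s'}\,ds',$$
and the $V^\dagger Z_{s'}$ are constant matrices of norm at most $R^2$. So $Z_s$ is a bounded and $C(1+s^2)$-Lipschitz function of $A_2$.

Let $S_1$ be good, and put
$$J_\Sigma=(1+\Sigma_1/\la)^{-1/2},\qquad J_\rho=(1+\rho_1/\la)^{-1/2},\qquad\chi=e^{-is\tilde H}\tilde WJ_\Sigma.$$
Then $\|\chi\|_{\mathrm{op}}\le\sqrt\la$, $\|\chi\|_\hs\le C$ and $h(\tilde H)^2Z_sJ_\Sigma=h(\tilde H)\chi$. By the adjoint of \eqref{doi},
$$h(\tilde H)\chi=h(H)\chi'+\chi'',\qquad\chi'=\chi+\mathsf K(V\iota^\dagger)^\dagger\chi,\qquad\chi''=\mathsf K(\tilde W\iota^\dagger)^\dagger\chi,$$
with
$$\|\chi'\|_{\mathrm{op}}\le C\beta\sqrt\la,\qquad\|\chi'\|_\hs\le C\beta,\qquad\|\chi''\|_\hs\le C\beta\sqrt\la.$$

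By \eqref{lip}, $\hat e=J_\rho T(e)$, where $T$ is a linear map of norm at most $C$. With $\psi=J_\rho h(H)$, we thus have
$$J_\Sigma M(e)=\int m_{\beta/2}(s)\,\E_2\big[(\psi\chi'+J_\rho\chi'')^*\,T(e)\,Z_s\big]\,ds.$$
Moreover, $\E_2[\psi\psi^*]=J_\rho\rho_1J_\rho\le\la$ and $\E_2\|\psi\|_2^2\le4$. Apply lemma \ref{level}, with $p=L^5$, to $\psi/2$ and $\chi'/(C\beta)$, and apply lemma \ref{cross} to the term in $\chi''$. Integrating over $s$, we get
$$\Big(\sum_e\|J_\Sigma M(e)\|_2^2\Big)^{1/2}\le C\beta^4L^5\,v\sqrt\la.$$

Now $U\,\partial_eU+\partial_eU\,U=\partial_e\Sigma_1$. In an eigenbasis of $U$, this gives
$$\|\partial_eU\|_2\le2\|U^{-1}M(e)\|_2=2\la^{-1/2}\|J_\Sigma M(e)\|_2.$$
So $\sum_e\|\partial_eU\|_2^2\le CL^{42}v^2$ for $S_1$ good. The Poincar\'e inequality for $S_1$ gives \eqref{cu}.

Steps IV to VI apply equally to the index $2$, and define $\Sigma_2$.

\subsection*{Step VII: proof of \eqref{key}}
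For a random matrix $M$, let $N(M)$ be the supremum of $|\E\Tr(bM)|$ over the random matrices $b$ such that $\|b\|\le1$ and $\la\E\|b\|_2^2\le1$. Then
$$N(M)\le\E\|M\|_1,\qquad N(M)^2\le\la^{-1}\E\|M\|_2^2,\qquad N(\E M)\le N(M),$$
and multiplication on either side by a random contraction does not increase $N$. We write $M\approx M'$ if $N(M-M')\le C\kappa$.

Write $U=\sqrt\la+U_0$. Then $\Sigma_1=2\sqrt\la\,U_0+U_0^2$, and $\E\|U_0\|_2^2\le\E\Tr\Sigma_1\le C$. By \eqref{cu},
$$\sqrt\la\,U_0\approx\sqrt\la\,\E U_0,\qquad\E\|U_0^2-(\E U_0)^2\|_1\le C\kappa.$$
So $\Sigma_i\approx\sigma_i:=\E\Sigma_i$, and \eqref{rs} gives $\rho_i\approx r_i\sigma_ir_i$. Consequently,
$$g^{-1}(\E\Pi)g^{-1}\approx\sigma_i+\K_i\sigma_i,\qquad\E[(A_i+\omega_i)\Pi]=\E[r_i^{-1}\rho_i]\approx\sigma_ig.$$
Add the second relations for $i=1,2$, and use \eqref{hpi} and $\omega_1+\omega_2+t=g^{-1}$. This gives $g^{-1}(\E\Pi)g^{-1}\approx\sigma_1+\sigma_2$. Hence $\sigma_2\approx\K_1\sigma_1$ and $\sigma_1\approx\K_2\sigma_2$, that is,
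$$(1-\K)(\sigma_1,\sigma_2)\approx0.$$

The transpose of $\K$ for the trace pairing is $\Gamma\K\Gamma^{-1}$, where $\Gamma(M_1,M_2)=(gM_2g,gM_1g)$. By proposition \ref{sub}(ii), both $(1-\K)^{-1}$ and its transpose are thus bounded for $\|\cdot\|$. By duality and interpolation, they are bounded for $\|\cdot\|_2$. So $(1-\K)^{-1}$ is bounded for $N$ on constant matrices. Therefore $\sigma_i\approx0$, and $\rho_i\approx0$.

Finally, the matrices $b_i=J_iD_iJ_i$ satisfy $\|b_i\|\le1/(4\alpha)$ and $\la\E\|b_i\|_2^2\le\mathcal E\le1/\alpha$. By \eqref{en}, $\mathcal E\le C(N(\rho_1)+N(\rho_2))\le C\kappa$. This proves \eqref{key}, and the theorem.\hfill$\square$

\begin{thebibliography}{99}
\bibitem{ACDGM} B. Au, G. C\'ebron, A. Dahlqvist, F. Gabriel, C. Male, \emph{Large permutation invariant random matrices are asymptotically free over the diagonal}, arXiv:1805.07045.
\bibitem{BBvH} A. Bandeira, M. Boedihardjo, R. van Handel, \emph{Matrix concentration inequalities and free probability}, Invent. Math. 234 (2023).
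\bibitem{BKNPW} A. Bandeira, D. Kunisky, P. Nizi\'c-Nikolac, L. Pesenti, R. Wang, \emph{Matrix concentration and equivalent operators on Fock spaces}, arXiv:2610.01982.
\bibitem{BMS} S. Belinschi, T. Mai, R. Speicher, \emph{Analytic subordination theory of operator-valued free additive convolution and the solution of a general random matrix problem}, J. Reine Angew. Math. 732 (2017).
\bibitem{BG1} F. Benaych-Georges, \emph{Rectangular random matrices, related free entropy and free Fisher's information}, arXiv:math/0512081.
\bibitem{BG2} F. Benaych-Georges, \emph{Rectangular random matrices, related convolution}, arXiv:math/0507336.
\bibitem{BvH} T. Brailovskaya, R. van Handel, \emph{Universality and sharp matrix concentration inequalities}, Geom. Funct. Anal. 34 (2024).
\bibitem{BDJ} N. Brown, K. Dykema, K. Jung, \emph{Free entropy dimension in amalgamated free products}, arXiv:math/0609080.
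\bibitem{BO} N. Brown, N. Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Amer. Math. Soc., 2008.
\bibitem{CM} B. Collins, C. Male, \emph{The strong asymptotic freeness of Haar and deterministic matrices}, arXiv:1105.4345.
\bibitem{EH} C. Earle, R. Hamilton, \emph{A fixed point theorem for holomorphic mappings}, Proc. Sympos. Pure Math. 16 (1970).
\bibitem{HT} U. Haagerup, S. Thorbj{\o}rnsen, \emph{A new application of random matrices: $\mathrm{Ext}(C^*_{\mathrm{red}}(F_2))$ is not a group}, Ann. of Math. 162 (2005).
\bibitem{HuT} D. Huang, J. Tropp, \emph{From Poincar\'e inequalities to nonlinear matrix concentration}, arXiv:2006.16561.
\bibitem{Ka} V. Kargin, \emph{Subordination for the sum of two random matrices}, Ann. Probab. 43 (2015).
\bibitem{Kl} B. Klartag, \emph{Logarithmic bounds for isoperimetry and slices of convex sets}, Ars Inven. Anal. (2023).
\bibitem{Le} F. Lehner, \emph{Computing norms of free operators with matrix coefficients}, Amer. J. Math. 121 (1999).
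\bibitem{MM} E. Meckes, M. Meckes, \emph{Spectral measures of powers of random matrices}, Electron. Commun. Probab. 18 (2013).
\bibitem{Pi} G. Pisier, \emph{A simple proof of a theorem of Kirchberg and related results on $C^*$-norms}, J. Operator Theory 35 (1996).
\bibitem{SV} R. Speicher, C. Vargas, \emph{Free deterministic equivalents, rectangular random matrix models, and operator-valued free probability theory}, with an appendix by T. Mai, arXiv:1110.1237.
\bibitem{V1} D. Voiculescu, \emph{Limit laws for random matrices and free products}, Invent. Math. 104 (1991).
\bibitem{V2} D. Voiculescu, \emph{The coalgebra of the free difference quotient and free probability}, Internat. Math. Res. Notices (2000).
\end{thebibliography}

\end{document}
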